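# On the dimension of the singular set in optimal transportation without the condition A3w

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the weak Ma–Trudinger–Wang condition A3w is necessary for singular sets of optimal mappings to have codimension at least one. For every smooth non-degenerate cost function in dimension $n\ge2$ which violates A3w at one point, we construct smooth connected domains and smooth densities, positive and Hölder continuous up to the boundary, for which the singular set has Hausdorff dimension greater than $n-1$. Thus the bound $n-1$, recently proved for the quadratic cost, fails for all the costs $|x-y|^p$ with $p>1$, $p\ne2$, and on every Riemannian manifold with a negative sectional curvature. The method is an infinite subdivision of one domain into thin cells whose images line up along a hypersurface.

## 1. Introduction

The subject of this paper is the size of the set on which an optimal mapping is singular, for cost functions outside the regularity theory of Ma, Trudinger and Wang.

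Let $\Omega,\Omega^*\subset\mathbb R^n$ be bounded domains with probability densities $f,g$. With the sign convention of Trudinger and Wang [TW], an optimal mapping maximizes
$$\int_\Omega c(x,T(x))f(x)\,dx \tag{1.1}$$
among the mappings which push $f$ forward to $g$. The basic conditions on the smooth cost function $c$ are the following.

(A1) The mappings $c_x(x,\cdot)$ and $c_y(\cdot,y)$ are one-to-one. Their inverses are denoted by $Y(x,\cdot)$ and $X(y,\cdot)$.

(A2) $\det c_{x,y}\neq0$.

Locally, A1 follows from A2. Under these conditions the optimal mapping is unique almost everywhere and has the form $Tu=Y(\cdot,Du)$, see [V]. The potential $u$ is a semi-convex weak solution of the second boundary value problem
$$\det\{D^2u-A(\cdot,Du)\}=|\det c_{x,y}|\,\frac{f}{g\circ Tu},\qquad Tu(\Omega)=\Omega^*, \tag{1.2}$$
where $A(x,p)=c_{xx}(x,Y(x,p))$. Its regularity is governed by the condition

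(A3w) $D_{p_kp_l}A_{ij}\,\xi_i\xi_j\eta_k\eta_l\ge0$ whenever $\xi\perp\eta$.

After the work of Caffarelli [C] on the quadratic cost, interior regularity was proved in [MTW] under the strict form of this condition. Global regularity was proved in [TW] under A3w, for uniformly $c$-convex domains. Loeper [L] showed that optimal mappings can be discontinuous whenever A3w fails.

In the absence of A3w or of convexity one has partial regularity. For smooth densities bounded away from zero and infinity, the optimal mapping is smooth outside a closed null set. This is due to Figalli [F] and Figalli and Kim [FK] for the quadratic cost, and to De Philippis and Figalli [DF2] for general costs. The problem of estimating this set more precisely was raised in [DF1].

The natural guess for its dimension is at most $n-1$, the bound for the set where a convex function is not differentiable [Z]. For the quadratic cost, Chen, Li, Li, Liu and Wu [CLLLW] have recently proved this bound. Their hypotheses are that $\Omega,\Omega^*$ are bounded connected $C^\infty$ domains, and that $f\in C^\infty(\Omega)$ and $g\in C^\infty(\Omega^*)$ are bounded away from zero and infinity.

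We show that the corresponding statement is false for every cost which violates A3w. We use the smallest natural singular set, namely the set $\Sigma$ of points having no neighbourhood in which $T$ agrees almost everywhere with a continuous mapping.

**Theorem 1.1.** *Let $n\ge2$. Let $c$ be $C^\infty$ near $(x_0,y_0)$ and satisfy A2, and suppose that A3w fails at $(x_0,y_0)$. Then in any neighbourhoods of $x_0$ and $y_0$ there are bounded connected $C^\infty$ domains $\Omega,\Omega^*$ and probability densities*
$$f\in C^\infty(\Omega)\cap C^{0,1/5}(\overline\Omega),\qquad g\in C^\infty(\overline{\Omega^*}),$$
*positive on the closed domains, such that $\Sigma$ contains a compact subset of $\Omega$ of Hausdorff dimension at least $n-1+10^{-6}$.*

Since the cost is given in advance, and may be real analytic, the theorem applies to the standard examples.

**Theorem 1.2.** *The conclusion of Theorem 1.1 holds, in every dimension $n\ge2$, for the minimization of $\int|x-T(x)|^pf$ with $p>1$, $p\ne2$. It also holds for the minimization of the squared distance on any smooth Riemannian manifold which has a negative sectional curvature at some point.*

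Our domains are not $c$-convex, and $f$ is not smooth up to the boundary. Both features are permitted in [DF2] and [CLLLW]. We do not settle the case of densities which are $C^\infty$ up to the boundary, or positive on a whole closed manifold. The number $10^{-6}$ has not been optimized.

The proof starts from the two-branch potential of Loeper's counterexample. When A3w fails, the ridge between the branches can be bent freely while both remain elliptic. We open this ridge along infinitely many small lenses, and fill them with the images of the cells of a fractal partition. Cantor-type constructions for the classical Monge–Ampère equation go back to Mooney [M], and were used in optimal transportation by McCann and Rakshit [MR].

In Section 2 we introduce the charts and scales. The partition is defined in Section 3, and in Section 4 we solve (1.2) to infinite order in its cells. Section 5 shows that the resulting potential is $c$-convex. In Section 6 we enclose the images of the cells between two $C^{2,1/4}$ graphs. Section 7, the only place where the failure of A3w is used, completes the proof of Theorem 1.1. Theorem 1.2 is derived in Section 8.

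## 2. Normal charts

Condition A3w is symmetric in $x$ and $y$ [TW]. It is convenient to interchange the two variables, so that **from now on the singular set is constructed in $\Omega^*$**, for the optimal mapping from $g$ to $f$. The regularity classes of $f$ and $g$ are interchanged accordingly.

For a function $v(y)$ we put
$$Sv=X(\cdot,Dv),\qquad W=D^2v-c_{yy}(Sv,\cdot), \tag{2.1}$$
and call $v$ *elliptic* if $W>0$. In that case $Sv$ is a local diffeomorphism, and $y$ is a strict local maximum point of $c(Sv(y),\cdot)-v$. The neighbourhoods involved are uniform under small $C^2$ perturbations of $v$. The local $c$-transform, $u(Sv(y))=c(Sv(y),y)-v(y)$, is elliptic in the analogous sense.

These notions, and A3w, are unaffected by separate changes of coordinates in $x$ and $y$. They are also unaffected by adding functions of $x$ alone or of $y$ alone to the cost and the potentials [L, KM].

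We use coordinates of the kind employed in [FKM]. Given $(\bar x,\bar y)$, take $c_x(\bar x,y)-c_x(\bar x,\bar y)$ as the new $y$. As the new $x$, take the linear transform of $c_y(x,\bar y)-c_y(\bar x,\bar y)$ whose differential at $\bar x$ is the identity. After subtracting $c(x,\bar y)+c(\bar x,y)-c(\bar x,\bar y)$ we have
$$c=x\cdot y+R(x,y),\qquad R=O(|x|^2|y|^2). \tag{2.2}$$
We call this a *normal chart*. In it, $A(0,p)=R_{xx}(0,p)$. Hence, after a linear change of variables, there is a normal chart at $(x_0,y_0)$ in which
$$R_{x_1x_1y_2y_2}(0,0)<0. \tag{2.3}$$
This is the *root chart*, and all densities refer to its Lebesgue measure.

Write $x=(x_1,x_2,x'')$ and $y=(y_1,y_2,y'')$, and put
$$x'=(x_1,x''),\qquad y'=(y_2,y''),\qquad t=y_2 .$$
The variables $x'',y''$ are absent when $n=2$. In every normal chart we further subtract $\frac12|x''|^2+\frac12|y''|^2$, to obtain the *reduced form*
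$$c=x_1y_1+x_2y_2-\tfrac12|x''-y''|^2+R. \tag{2.4}$$

The construction proceeds by generations $j=0,1,\dots$, of sizes $r_{j+1}=r_j^{1.01}$, where $r_0$ is sufficiently small. Within a generation of size $r$ we write
$$\tau=r^{1/100},\quad \delta=\tau^{1/1000},\quad \theta=\tau^{3/2}=\delta^N,\quad \varepsilon=r^{1/4}=\tau^{25}, \tag{2.5}$$
where $N=1500$. A tilde denotes the next generation, so that $\tilde r=r\tau$, $\tilde\delta=\delta^{1.01}$ and $\tilde\tau=\tau\delta^{10}$. We also need
$$\lambda=\tau\tilde\delta,\qquad d=40\lambda,\qquad h=\tau\delta,\qquad w=d\tau\delta^3,\qquad M=\tau^2\delta^{-4}. \tag{2.6}$$
Note that $w\theta\ge\tau^4$ and $M\le\delta\theta$. In Sections 2 to 6, constants are independent of the generation and of $r_0$.

In a chart of size $r$, the *scaled variables* are obtained by dividing $x',y'$ by $r$, the coordinates $x_2,y_1$ by $r^{5/2}$, and the cost and potentials by $r^{7/2}$. On bounded sets, and in every $C^k$ norm, we then have
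$$c=x_1y_1+x_2y_2-\tfrac12r^{-3/2}|x''-y''|^2+O(r^{1/2}), \tag{2.7}$$
$$X(y,p)=(p_1,p_2,y'')+O(r^{1/2}). \tag{2.8}$$

Suppose that a chart of the next generation is centred at $(\bar x,\bar y)$, where $\bar x=X(\bar y,p)$, $p''=0$, and $\bar y,p$ are bounded in the scaled variables. By (2.2), the unscaled change of chart is a translation, up to errors $O(r^3)$ in the coordinates and $O(r^4)$ in the potentials. In scaled variables this reads
$$\begin{aligned} x&=\bar x+\tau(\tilde x_1,\theta\tilde x_2,\tilde x''),\qquad y=\bar y+\tau(\theta\tilde y_1,\tilde y_2,\tilde y''),\\ v&=v(\bar y)+\bar x_1(y_1-\bar y_1)+\bar x_2(y_2-\bar y_2)+\theta\tau^2\tilde v, \end{aligned}\tag{2.9}$$
with a corresponding formula for $u$. The errors are $O(r^{1/2})$ in every $C^k$ norm. After division by $\theta\tau^2$ they are still $O(\tilde\varepsilon)$.

The unscaled differentials of these changes of chart are $I+O(r^2)$. Their compositions are normal charts centred within $O(r_0)$ of the origin, with linear parts $I+O(r_0)$. Therefore all our charts are uniformly smooth and uniformly close to the root chart.

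## 3. The subdivision

A *wall* is a smooth graph $y_1=b(y')$ together with a smooth function on it, its potential. Suppose that the heights of two walls differ by $m\ge0$ and their potentials by $\sigma m$, with $\sigma$ smooth. We call the open region between them a *cell*, of thickness $m$ and slope $\sigma$.

A *packet* of size $r$ is a normal chart together with a base wall $(b_*,v_*)$ which, in scaled variables and in every $C^k$ norm, satisfies
$$b_*=O(\varepsilon),\qquad v_*=\tfrac12t^2+O(\varepsilon)\qquad\text{for } |y'|_\infty\le4. \tag{3.1}$$
The root packet has $b_*=0$ and $v_*=\frac12t^2$. In each packet we shall build finitely many walls. On some of them the second $t$-derivative of the potential drops from $1$ to $\theta$ over short intervals, and there we place the packets of the next generation.

In this section and the next, the notation $F=O(a)$ means that $F$ and all its derivatives with respect to $y'/h$ are bounded by constant multiples of $a$.

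Fix smooth functions $\chi,\zeta,\xi$ as follows.

- $0\le\chi(y')\le1$, $\chi=1$ for $|y'|\le\frac12$, and $\chi>0$ exactly for $|y'|<1$.
- $\zeta:\mathbb R\to[0,1]$ is even, vanishes on $[0,\frac15]$, and equals $1$ on $[\frac14,\infty)$.
- $\xi:\mathbb R\to[0,\infty)$ is even, vanishes on $[0,5]$, equals $1$ on $[10,\infty)$, and satisfies $\int(1-\xi^N)=0$.

There is then a function $\psi$, supported in $[-10,10]$, with $\psi''=1-\xi^N$. Since $\theta=\delta^N$, we have
$$|(\zeta^N)^{(k)}|\le C_k\delta^{-k}(\zeta^N+\theta), \tag{3.2}$$
and likewise for $\xi$.

Let $\mathcal T=20\tau\mathbb Z\cap[-\frac16,\frac16]$, and define
$$G(y')=\tau^2\big(1-\zeta^N(|y''|)\big)\sum_{\bar t\in\mathcal T}\psi\Big(\frac{t-\bar t}{\tau}\Big),$$
$$\phi_i=\theta+(1-\theta)\zeta^N(id/\delta),\qquad K_i=1-(1-\phi_i)G_{tt}.$$
The function $G$ is supported in $|y'|<\frac13$. By (3.2),
$$\phi_{i+1}-\phi_i=O(d\delta^{-2}\phi_i),\qquad \phi_{i+1}-2\phi_i+\phi_{i-1}=O(d^2\delta^{-4}\phi_i). \tag{3.3}$$
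We may write $K_i=\phi_i+(1-\phi_i)(1-G_{tt})$, where $1-G_{tt}=\zeta^N+(1-\zeta^N)\xi^N$ is comparable with $\zeta^N+\xi^N$. Using (3.2) again, we obtain
$$\theta\le\phi_i\le K_i\le C,\qquad |D^kK_i|\le C_kh^{-k}K_i,\qquad \phi_i/K_i=O(1). \tag{3.4}$$

Let $I=\lfloor\delta/d\rfloor$. Define numbers $Z_i$ by $Z_{-I-1}=Z_{-I}=0$ and
$$Z_{i+1}-2Z_i+Z_{i-1}=d\mu_i,\qquad \mu_i=d\tau^2\delta^{-5}\phi_i+w\theta,\qquad |i|\le I.$$
Then $w\theta\le\mu_i\le\frac32w\phi_i$ and $\sum\mu_i\le CM$. Put
$$H_i=(1-\phi_i)G+Z_i,\qquad B_i=(H_{i+1}-H_i)/d,\qquad \sigma_i=id+\lambda t.$$
The walls of the packet are the base wall, which has index $-I-1$, and for $|i|\le I$ the walls
$$b_i=(1-\chi)b_*+\chi B_i,\qquad v_i=(1-\chi)v_*+\chi\big(\tfrac12t^2+\sigma_iB_i-H_i\big). \tag{3.5}$$
The *body* of the packet is the closed region between its two outer walls, over $|y'|\le1$.

By (3.3), $B_i-B_{i-1}=\mu_i(1+O(\delta))$. Moreover
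$$(\sigma_iB_i-H_i)-(\sigma_{i-1}B_{i-1}-H_{i-1})=\sigma_i(B_i-B_{i-1}).$$
So the $i$-th cell, which lies between the walls $i-1$ and $i$, has
$$m=\chi\mu_i(1+O(\delta)),\qquad \sigma=\sigma_i+O(w). \tag{3.6}$$
Here $\sigma=\sigma_i$ except for $i=-I$, where (3.1) gives an error $O(\varepsilon\tau^{-4})$.

Next we estimate $k_i(s)=\partial_t^2v_i-s\,\partial_t^2b_i$. Where $\chi=1$ we have
$$k_i(s)=K_i+2\lambda\,\partial_tB_i+(\sigma_i-s)\,\partial_t^2B_i,$$
with $\partial_tB_i=O(\tau\delta^{-2}\phi_i)$ and $\partial_t^2B_i=O(\delta^{-2}\phi_i)$. Where $|y'|\ge\frac13$ we have $K_i=1$, and $B_i,H_i$ are constants of size $O(M)$. It follows that
$$k_i(s)=K_i(1+O(\delta))\qquad\text{if } s=\sigma_i+O(d). \tag{3.7}$$
On the two outer walls there is no contribution from $G$, so that
$$k_i(s)=1+O(\delta)\qquad\text{if } |s|\le1,\quad i\in\{-I-1,I\}. \tag{3.8}$$
The same formulae give
$$Db_i,\ Dv_i=O(1),\qquad D^2b_i=O(\delta^{-2}\phi_i),\qquad D^2v_i=O(\delta^{-2}). \tag{3.9}$$

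We now define the next generation. Consider a wall with $|i|d\le\delta/6$, and a point $\bar y'=(\bar t,\bar y'')$ with
$$\bar t\in\mathcal T,\qquad \bar y''\in20\tau\mathbb Z^{n-2},\qquad |\bar y''|\le\tfrac16. \tag{3.10}$$
For this wall $\phi_i=\phi_{i+1}=\theta$. On the cube $|y'-\bar y'|_\infty\le5\tau$, therefore, $b_i$ is constant, and $v_i$ is a function of $t$ alone with second derivative $\theta$.

Let $\bar y$ be the point of the wall over $\bar y'$, and put
$$\bar x=X\big(\bar y,((i+\tfrac12)d,\ \partial_tv_i,\ 0)\big).$$
By (2.9), the wall satisfies (3.1) in the chart of size $\tilde r$ at $(\bar x,\bar y)$. Thus it is the base wall of a new packet, which we call a *child*.

We distribute the walls with $|i|d\le\delta/6$ equally among the values $\bar t\in\mathcal T$, discarding the remainder. On each wall we place children only at its assigned value $\bar t$, but at all $\bar y''$ in (3.10). In this way

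> (3.11) each point (3.10) carries the same number $L\ge C^{-1}\delta/\tilde\delta$ of children, on different walls.

That $L$ is large is the source of the excess dimension. That each wall uses only one $\bar t$ will make the images of the cells line up along a graph.

A child on the wall $i$ occupies part of the cell $i+1$. Near the child, we replace the left wall of that cell by the last wall of the child. We check that (3.6) survives.

By (2.9) and (3.5), the height of the left wall increases by some $m_1\ge0$, and its potential by $(i+\frac12)d\,m_1+m_2$. These functions are supported within $2\tau$ of $\bar y'$, and
$$m_1=O(\theta\tau\tilde M),\qquad m_2=O(d\theta\tau\tilde M),\qquad \tilde M\le\tau^2\delta^{15}.$$
Here $m\ge\frac12w\theta$. So the relative change in the thickness is $O(\tau)$, and the change in the slope is $O(\tilde M\delta^{-3})=O(w)$. We have proved the following.

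**Lemma 3.1.** *The construction can be continued through all generations. The estimates (3.6)–(3.9) hold in every packet, both before and after the insertion of its children. The right wall of its $i$-th cell is always $(b_i,v_i)$.*

Walls which meet at a point agree there to infinite order, as do their potentials, since $\chi$ is flat at its zeros.

## 4. The equation in a cell

We look for a potential in the $i$-th cell which takes the given values on its walls, and for which $Sv$ has Jacobian $1$ in the root chart. Write $\phi=\phi_i$ and $K=K_i$, and set
$$y_1=b_i(y')+w\phi z,\qquad v=v_i(y')+w\phi z\,\sigma(y')+w^2\phi\,q(z,y'). \tag{4.1}$$
The cell is given by $-z_*<z<0$, where $z_*=m/(w\phi)=O(1)$ and $0\le z_*\le2$. The boundary conditions are $q=0$ for $z=0$ and for $z=-z_*$. We construct $q$ on the larger set $|z|\le3$, $|y'|_\infty\le4$. From now on the $O$ notation includes derivatives in $z$.

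Use the frame consisting of $e_1$ and the coordinate tangent vectors of the wall $b_i$. By (2.7) and (3.9), the $y''$ block of $W$ is $r^{-3/2}(I+O(\varepsilon))$, and the entries which couple it to the first two directions are $O(\delta^{-2})$. After eliminating this block, the equation becomes
$$\begin{aligned}(\phi^{-1}q_{zz}+E_1)\big(k_i(\sigma)+w\phi z\sigma_{tt}+w^2\phi q_{tt}-wq_z\partial_t^2b_i+E_2\big)&\\ -(\sigma_t+wq_{zt}+E_3)^2&=B.\end{aligned}\tag{4.2}$$
Here $\frac12\le B\le2$. If $\nabla$ denotes differentiation in $(z,y'/h)$, then $B$ and $E_l/\varepsilon$ are uniformly smooth functions of $(z,y'/h,\delta\nabla q,\delta\nabla^2q)$, as long as the last two arguments are bounded by $1$.

Observe that $w/h=d\delta^2$. Divide the second factor in (4.2) by $K$, and use (3.4), (3.6), (3.7) and (3.9). The equation takes the form
$$q_{zz}=\mathcal N(z,y'/h,\delta\nabla q,\delta\nabla^2q),\qquad \mathcal N=(B+o(1))\,\phi/K, \tag{4.3}$$
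where every derivative of $\mathcal N$ is uniformly bounded.

The linear problem $q_{zz}=F$, with our boundary conditions, is solved by
$$\mathcal GF=z^2P(z,y')+zz_*P(-z_*,y'),\qquad P(z,y')=\int_0^1(1-s)F(sz,y')\,ds.$$
This operator is uniformly bounded on each $C^k$, including where $z_*=0$.

Put $q^0=0$ and $q^{l+1}=\mathcal G\mathcal N[q^l]$. By induction, $q^l=O(1)$ and $q^{l+1}-q^l=O(\delta^l)$, with constants depending on $l$. Hence there are numbers $\delta_l^*\downarrow0$ such that, for $\delta\le\delta_l^*$, the iterates up to $q^{l+1}$ are defined and
$$\|q^{l+1}-q^l\|_{C^{l+2}}\le\delta^{l-1}.$$
We take $q=q^l$ with the largest such $l$. Then $q=O(1)$. The error in (4.3) equals $(q^l-q^{l+1})_{zz}$, and so is $O(\delta^k)$ for every $k$.

Since $r$ is a fixed power of $\delta$, the Jacobian $J$ of $Sv$ in the root chart satisfies
$$J=1+O(r^k)\qquad\text{for every }k. \tag{4.4}$$
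In our frame $W_{11}$ is comparable with $1/K$, $W_{22}$ is comparable with $K$, and $W_{12}=o(1)$. Thus $v$ is elliptic, with
$$W\ge C^{-1}\operatorname{diag}(1,\theta,r^{-3/2}I). \tag{4.5}$$

We turn to the image of the cell. By (2.8), the point $x=Sv(y)$ satisfies
$$x_1=\sigma+wq_z+O(\varepsilon)=id+\lambda t+O(w),\qquad x''=y''+O(\varepsilon), \tag{4.6}$$
and $x_2=t+o(1)$.

Fix $x''$ with $|x''|_\infty\le3$, and regard $(x_1,x_2)$ as a function on the $(z,t)$ rectangle. We have $\partial_tx_1=\lambda(1+O(\delta^2))>0$ and $\partial_zx_1\ge C^{-1}w\theta>0$. So the level sets of $x_1$ are connected arcs. The Jacobian is positive, so $x_2$ decreases strictly with $z$ along each arc.

Therefore $Sv$ is one-to-one. It maps the two walls onto graphs $x_2=a(x')$, and the cell onto the region between them. These graphs are defined at least for $|x_1-id|\le2\lambda$, $|x''|_\infty\le2$. They coincide where $|x_1-id|\ge1.1\lambda$ or $|x''|\ge1.1$. Their derivatives of order $k$ are bounded by $C_k(\lambda h)^{-k}\le C_k\tau^{-3k}$.

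Define the *tube* of the packet by
$$|x_1|\le3\delta,\qquad |x_2|\le5,\qquad |x''|_\infty\le3. \tag{4.7}$$
The tube of a child on the wall $i$ lies in the tube of its parent, and in the slab $|x_1-(i+\frac12)d|\le4\lambda$. Recall that $d=40\lambda$, and that children on the same wall are separated in $x''$. Hence the tubes of the children, and the images of the sets $\{|z|\le3,\ |y'|\le2\}$ belonging to the cells, have pairwise disjoint projections to the $x'$ space.

For each cell we now take $1/J-1$, multiply it by a cut-off function which equals $1$ on the cell and is supported in $\{|z|<3,\ |y'|<2\}$, and transfer the result to the $x$ space. The derivatives of each order of $(Sv)^{-1}$ are bounded by a fixed power of $1/r$. The supports are disjoint over all cells and generations. So by (4.4) the sum of these functions converges in $C^\infty$, and we obtain the following.

**Lemma 4.1.** *The mappings $Sv$ are diffeomorphisms of the cells onto pairwise disjoint sets. There is a single function $f_1\in C^\infty(\mathbb R^n)$, $f_1\ge\frac12$, such that each of them pushes Lebesgue measure forward to $f_1\,dx$ on its image.*

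## 5. Global $c$-convexity

Let $\mathcal Y$ be the closed region between the outer walls of the root packet, over its whole cube. Let $v^j$ be the continuous function on $\mathcal Y$ obtained by stopping the construction at generation $j$.

For $j'>j$, the functions $v^{j'}$ and $v^j$ agree outside the bodies of generation $j$. They are uniformly Lipschitz in $y_1$. So $v^j$ converges uniformly to a function $v$, and we put
$$u_0(x)=\max_{y\in\mathcal Y}\{c(x,y)-v(y)\}. \tag{5.1}$$
Without A3w, local supports of $v^j$ need not be global, so this property requires a proof.

By (4.6) and (2.9), $\partial_1v^j$ increases strictly across every wall. In particular, in the scaled variables of a child, the two neighbouring cells of its parent satisfy
$$18\tilde\delta\le|\partial_1v^j|\le22\tilde\delta, \tag{5.2}$$
with the negative sign on the left.

In a cell, a *subgradient* of $v^j$ is its gradient. On a wall, it is a covector $p$ whose tangential part is the differential of the potential, and whose component $p_1$ lies between the values of $\partial_1v^j$ in the two adjacent cells. Cells of thickness zero are included here, by means of (4.1). Beyond the outer walls of the root the values are taken to be $\mp\infty$. This notion does not depend on which of our charts is used.

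Let $x$ lie in the root tube, and put $\Psi=c(x,\cdot)-v^j$. Suppose that $c_y(x,y)$ is a subgradient at a point $y$ of a wall. Then

> (5.3) the restriction of $\Psi$ to that wall has negative definite Hessian at $y$.

Indeed, consider the negative of this Hessian in the scaled variables of the wall. Its $tt$ entry is $k_i(c_{y_1})+O(\varepsilon)\ge\theta/2$, by (3.7), (3.8) and (5.2). Its $y''$ block is $r^{-3/2}(I+o(1))$, and its mixed entries are $O(\delta^{-2})$.

Now pass to the unscaled root chart. In a cell, $D^2\Psi=-W+O(r_0)$, and by (4.5) this is negative definite in the variables $(y_1,y'')$. The walls and their potentials are small in $C^2$, by (3.9) and the scaling. So on each wall the $y''$ Hessian of $\Psi$ is $-I+o(1)$.

In particular $\Psi$ is strictly concave in $y_1$. Let $F(y')=\max_{y_1}\Psi$. The maximum point $y$ depends continuously on $y'$.

Any sequence tending to $y'$ has a subsequence whose maximum points lie in one cell or on one wall. Along it, $F$ agrees with a smooth function $\hat F$. This is either the critical value in $y_1$ of the extension of $\Psi$ given by (4.1), or the restriction of $\Psi$ to the wall. Only finitely many $\hat F$ occur.

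All these functions have the same gradient at $y'$. If $y$ lies on walls, that gradient is the derivative of $\Psi$ along their common tangent plane. Thus $F$ is continuously differentiable. We draw two conclusions.

1. Each $\hat F$ has negative definite $y''$ Hessian at $y'$. Hence $F$ is strictly concave in $y''$.
2. If $DF(y')=0$, then $c_y(x,y)$ is a subgradient. By (4.5) or (5.3), each $\hat F$ then has negative definite Hessian. Hence $y'$ is a strict local maximum point of $F$.

By (2.8) and (2.9), $D_{y''}F=x''-y''+o(r_0)$. So the maximum $F_1(t)=\max_{y''}F$ is attained at a unique interior point. The function $F_1$ is differentiable, and each of its critical points is a strict local maximum point. On an interval, such a critical point is a global maximum point. Letting $j\to\infty$, we obtain the following.

**Lemma 5.1.** *Let $x$ lie in the root tube, and let $y\in\mathcal Y$ lie over the interior of the root cube. If $c_y(x,y)$ is a subgradient of $v^j$ at $y$ for all large $j$, then $u_0(x)+v(y)=c(x,y)$.*

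## 6. Enclosing the images of the cells

We first show that, in the scaled variables of any packet,
$$u_0\le1/r\qquad\text{in the tube.} \tag{6.1}$$
At the points of the base wall with $t=\frac32$, all slopes $|p_1|\le18\delta$ occur among the subgradients, by (5.2). The corresponding points $X(y,p)$ form a graph $x_2=\frac32+O(\varepsilon)$ which crosses the whole tube. On this graph $|u_0|\le C$, by Lemma 5.1.

Before scaling, $|\partial_2u_0|\le Cr_0$, since $\mathcal Y$ has diameter $O(r_0)$. After scaling this bound becomes $Cr_0/r$, and (6.1) follows.

Call a pair $(a,\alpha)$ of functions of $x'$ *admissible* if $\alpha\ge u_0$ on the graph $x_2=a(x')$. By (6.1), the pair $(0,1/r)$ is admissible over the base of the tube. We call it the *axis* of the packet.

In each packet we define two admissible pairs $(a^\pm,\alpha^\pm)$, starting from the following data on disjoint sets.

- Over $|x_1-id|\le2\lambda$, $|x''|_\infty\le2$, take the upper and lower graphs which bound the image of the $i$-th cell, with $\alpha^\pm=u_0$. By Lemma 5.1, $\alpha^\pm$ is the smooth function $c(Sv(y),y)-v(y)$.
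- Over the base of the tube of a child, take the axis of the child for both pairs.

In a collar inside the boundary of each of these sets the two pairs agree. There we first interpolate $\alpha$ to $1/r$, and then interpolate $a$ to $0$. For a child, the collar is taken outside $\{|\tilde x_1|\le2\tilde\delta,\ |\tilde x''|_\infty\le2\}$. Elsewhere we use the axis $(0,1/r)$.

By (6.1) the resulting pairs are admissible. They equal the axis outside $\{|x_1|\le2\delta,\ |x''|_\infty\le2\}$. In unscaled variables they satisfy
$$|D^ka^\pm|+|D^k\alpha^\pm|\le C_kr^{5/2}(r\tau^3)^{-k}. \tag{6.2}$$

Begin with the pairs of the root. Replace the axis of each child by the pairs of that child, and continue through the generations. The changes made in one generation have disjoint supports. By (6.2) they are $O(r^{0.44})$ in $C^2$ and $O(r^{-0.59})$ in $C^3$. These bounds hold in the root chart too, since the changes of chart are uniformly smooth. By interpolation the changes are $O(r^{0.18})$ in $C^{2,1/4}$, so the process converges in that space.

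Outside the root tube we put $a^\pm=0$ and, in unscaled variables,
$$\alpha^\pm=r_0^{5/2}+r_0^{3/2}\zeta(|x'|/r_0^{1/2}).$$
These pairs are admissible, because (2.4) and (5.1) give
$$u_0\le C\big(|x|r_0^{5/2}+|x|^2r_0^2+r_0^{7/2}\big)\qquad\text{on } x_2=0.$$
We summarize the result.

**Lemma 6.1.** *There are admissible pairs $(a^\pm,\alpha^\pm)$ on a fixed neighbourhood of $x'=0$, with $C^{2,1/4}$ norms tending to zero with $r_0$, such that:*

(i) *$a^-\le a^+$, and $\{a^-<x_2<a^+\}$ is the union of the images of all the cells;*

(ii) *$\alpha^\pm=u_0$ on the respective graphs where $a^-<a^+$, and $\alpha^+=\alpha^-$ where $a^-=a^+$;*

(iii) *$a^\pm=0$ and $\alpha^\pm$ is constant for $|x'|\ge r_0^{1/2}$.*

## 7. Completion of the proof of Theorem 1.1

We now work in the unscaled root chart. We construct a smooth transport with three ends, attach the preceding construction to these ends, and estimate the dimension.

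**The smooth transport.** For the moment we use the form (2.2) of the cost. By (2.3) there is $c_0>0$ such that, near the origin,
$$R_{x_1x_1}\le-c_0|y|^2,\qquad R_{y_2y_2}\le-c_0|x|^2,\qquad R\le-c_0|x|^2|y|^2. \tag{7.1}$$
The first inequality holds for $y$ in a narrow cone about the $y_2$ axis, the second for $x$ in a narrow cone about the $x_1$ axis, and the third when both conditions hold.

Let $\ell$ be small and $\rho=\ell^2$. Let $\eta$ be a cut-off function, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Let $V=\frac12|y|^2+O(|y|^4)$ be the local $c$-transform of $\frac12|x|^2$. Put
$$\bar u_\pm=\tfrac12|x|^2+\eta(x_2/\ell)\big(\pm\rho x_2-\tfrac12x_1^2\big),$$
$$\bar v_L=V+\eta(y_1/\ell)\big(\tfrac12|y|^2-\tfrac12y_2^2-\rho y_1-V\big).$$

On the segments $x=\pm se_2$, $0\le s\le\ell$, we have $D^2\bar u_\pm=\operatorname{diag}(1-\eta,1+O(\ell),I)$, while $c_{xx}=O(|y|^2)$. By (7.1), $\bar u_\pm$ is elliptic there. In the same way $\bar v_L$ is elliptic on the segment $y=-se_1$, $0\le s\le2\ell$.

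Let $\Gamma$ be the union of the graph of $T(\frac12|x|^2)$ over the sphere $|x|=\ell$ and three arms. The arms are the graphs of $T\bar u_\pm$ and $S\bar v_L$ over the above segments, continued up to $|x|=\ell$. Their free ends are $(0,\pm\rho e_2)$ and $(-\rho e_1,0)$. Denote the potentials on $\Gamma$ by $\bar u,\bar v$; they vanish at the free ends.

We claim that, if $x$ and $y$ are coordinates of two *distinct* points of $\Gamma$, then
$$\bar u(x)+\bar v(y)>c(x,y),\qquad\text{unless } x=0\text{ and }y\in\{0,\pm\rho e_2\}. \tag{7.2}$$

Rescale lengths by $\ell$ and potentials by $\ell^2$. As $\ell\to0$, the difference of the two sides of (7.2) tends uniformly to half the squared distance between the $x$ coordinates of the two points. So we need only treat distances less than $\ell/10$.

Near the sphere, (7.2) follows from the ellipticity of $\frac12|x|^2$. On a single arm, the difference is a double integral of $c_{x,y}[\dot x,\dot y]$, which is positive. There remain points on different arms, with parameters $s,s'\le\ell/4$, where $\eta=1$.

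- If they lie on the two vertical arms, then $c\le0$, $\bar u\ge s^2/2$ and $\bar v\ge s'^2/3$.
- If $x=\pm se_2$ and $y=-s'e_1$, then $c=O(s^2s'^2)$ and $\bar u+\bar v\ge(s^2+s'^2)/2$.
- In the last case put $P=\rho+s$ and $Q=\rho+s'$. Then $x=-Pe_1+O(sP^2)$ and $y=\pm Qe_2+O(s'Q^2)$. By (7.1),
$$\bar u+\bar v-c\ge\tfrac13(s^2+s'^2)+\tfrac12c_0P^2Q^2-C\ell PQ(s+s')>0.$$

This proves (7.2), and we fix $\ell$. In particular $\Gamma$ projects one-to-one to the $y$ space, and $\bar v$ is a smooth elliptic function near the projection.

Returning to the reduced form (2.4), we have near the three ends
$$\bar u_\pm=\pm\rho x_2+\tfrac12x_2^2,\qquad \bar v_L=-\rho y_1+\tfrac12y_1^2.$$

Fix small neighbourhoods of the four points
$$(0,\rho e_2),\qquad(0,-\rho e_2),\qquad(-\rho e_1,0),\qquad(0,0). \tag{7.3}$$
Their size is to be much less than $\rho$, and so small that the local support property of Section 2 holds in them for $\bar u_\pm$ and $\bar v_L$.

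Suppose that we restrict the transport to a thin neighbourhood of $\Gamma$, perturb its potentials slightly in $C^2$, and add points close to $(0,0)$ with potentials close to zero. By (7.2), ellipticity and compactness, the inequality
$$u(x)+v(y)\ge c(x,y) \tag{7.4}$$
then holds whenever $(x,y)$ is outside the four neighbourhoods. It is strict there unless $x$ and $y$ correspond to each other. So we shall only have to verify (7.4), and injectivity, near the points (7.3).

**The two branches at the origin.** Let $\bar T_\pm=T\bar u_\pm$, and let $\Phi_\pm$ be the second component of $\bar T_\pm^{-1}$. We perturb $\bar u_\pm$ to a function $u_\pm$ which equals $\alpha^\pm$ on the graph of $a^\pm$, and for which $Tu_\pm$ maps that graph into the *smooth* hypersurface $\{\Phi_\pm=0\}$.

Omitting the signs, we require $\kappa=\partial_2u$ on the graph to satisfy
$$\Phi\big(Y(x,p)\big)=0,\qquad x_2=a(x'),\quad p'=D\alpha-\kappa Da,\quad p_2=\kappa.$$
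At the unperturbed data, the derivative of the left side in $\kappa$ is the $(2,2)$ entry of $(D^2\bar u-c_{xx})^{-1}$, which is positive. So there is a solution $\kappa$, close to $\pm\rho$ in $C^{1,1/4}$, and equal to $\pm\rho$ for $|x'|\ge r_0^{1/2}$.

With $s=x_2-a(x')$ and a mollifier $\omega$, put
$$u(x)=\alpha(x')+s\int\kappa(x'+s\hat x)\,\omega(\hat x)\,d\hat x+\tfrac12s^2 .$$
This function has the required value and gradient on the graph. Moving one derivative onto $\omega$ shows that it is close to $\bar u$ in $C^{2,1/4}$.

Let $\mathcal Z$ be the part of the graph over $|x'|\le r_0^{1/2}$. Near the rest of the graph, $u-\bar u$ is locally constant. Take a locally finite partition of unity on the complement of $\mathcal Z$, each member of which is supported either off the graph or where $u$ is smooth. Mollify the pieces of $u$ of the first kind, with errors summable in $C^{2,1/5}$. This does not change the value or gradient on the graph.

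We obtain elliptic functions $u_\pm$, close to $\bar u_\pm$ in $C^{2,1/5}$ and smooth outside $\mathcal Z_\pm$. We cut off the perturbation outside a fixed neighbourhood of the end. Write $T_\pm=Tu_\pm$. Then $\Phi_\pm\circ T_\pm$ is comparable with $x_2-a^\pm(x')$.

Near the origin $\pm\partial_2u_\pm\ge\rho/2$, while $|\partial_2u_0|\le Cr_0$. Lemma 6.1 therefore gives
$$\max\{u_+,u_0,u_-\}=\begin{cases}u_+,&x_2>a^+,\\ u_0,&a^-<x_2<a^+,\\ u_-,&x_2<a^-.\end{cases} \tag{7.5}$$

At the third end we put $v_L=\bar v_L+\frac12r_0^{3/2}y_2^2$, again with a fixed cut-off. On $y_1=0$ this is the potential of the base wall of the root.

**The domains and densities.** Choose a connected smooth domain $\Omega_0^*$ in a thin neighbourhood of the $y$ projection of $\Gamma$, with the following properties.

- Near $\pm\rho e_2$ it lies in $\{\pm\Phi_\pm>0\}$ and contains $\bar T_\pm\{|x|<3\beta,\ \pm x_2>0\}$. Here $\beta$ is small and independent of $r_0$.
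- Near $0$ it lies in $\{y_1<0,\ |y'|_\infty<4r_0\}$, and its boundary contains $\{y_1=0,\ |y'|\le2r_0\}$.

Let $\Omega^*$ be the interior of $\overline{\Omega_0^*}\cup\mathcal Y$. It is smooth and connected, since we have only replaced a flat piece of the boundary by the last wall of the root. On $\Omega_0^*$ let $v$ be the perturbed potential just constructed.

Choose a smooth positive function $f_0$ which equals $f_1$ near the origin, and which near $-\rho e_1$ is the push-forward of Lebesgue measure by $Sv_L$. Define
$$g=f_0(Sv)\,|\det DSv|\quad\text{in }\Omega_0^*,\qquad g=1\quad\text{in }\mathcal Y.$$
Then $g$ is positive and of class $C^{0,1/5}$ on $\overline{\Omega^*}$. It is smooth except on the two subsets $T_\pm(\mathcal Z_\pm)$ of $\partial\Omega^*$.

The images of the upper and lower ends meet along the ridge. One more modification will make their union a smooth domain. Let $m_0(x')\in[0,\beta]$ be smooth, and positive exactly for $|x'|<\beta$. Near $-\rho e_2$ define a smooth function $e$ by
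$$e(\bar T_-x)=-m_0(x')-x_2.$$
The part $\Lambda$ of the lower end on which $e<0$ is a lens. The set $\Omega_0^*\setminus\overline\Lambda$ is a connected smooth domain, whose closure avoids $T_-(\mathcal Z_-)$.

On the lower end we replace $v$ by $\max\{v,v+\epsilon e\}$, with $\epsilon>0$ small and with a fixed cut-off away from the end. Let $x$ be the new image of a point $y$ with $e(y)\ge0$. Then
$$\hat y:=T_-x=y+\epsilon W^{-1}De+o(\epsilon),\qquad\text{so that}\quad e(\hat y)>0. \tag{7.6}$$
Thus this part of the lower end is pulled away from the image of $\overline\Lambda$, and from $\{x_2\ge a^-\}$.

Let $S$ be the resulting mapping, defined on the cells, on $\Lambda$ and on $\Omega_0^*\setminus\overline\Lambda$. There are at most $C^jr_j^{-(n-1)}\delta_j^{-1}$ bodies of generation $j$, each of volume at most $Cr_j^{n+3/2}$. Hence $S$ is defined almost everywhere in $\Omega^*$. It is one-to-one by Lemma 6.1, (7.6) and the strict inequality in (7.4).

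Let $\Omega$ be the interior of the closure of its image. The image of $\Omega_0^*\setminus\overline\Lambda$ is connected, and its boundary is smooth except on $\mathcal Z_+$. Adding the images of the cells and of $\Lambda$ replaces the graph of $a^+$ over $|x'|<\beta$ by the image of the outer face of $\Lambda$. That image is a smooth hypersurface, and near its rim it is the graph $x_2=-m_0(x')$. Hence $\Omega$ is a connected smooth domain.

Let $f$ be the push-forward of $g$ by $S$. On the images of the upper end, the cells and $\Lambda$ it equals $f_0$, by Lemma 4.1. On the remaining part both $S$ and $g$ are smooth up to the boundary. So $f\in C^\infty(\overline\Omega)$ and $f>0$. We divide $f$ and $g$ by their common mass.

**Optimality.** Put $u(Sy)=c(Sy,y)-v(y)$. We verify (7.4) near the points (7.3).

First, $u\ge\max\{u_+,u_0,u_-\}$ near $x=0$. By (7.5) and Lemma 5.1 there is equality, except on the displaced part of the lower end. On that part, the local support property of $v+\epsilon e$ and (7.6) give
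$$u(x)\ge u_-(x)-\epsilon e(\hat y)\ge u_-(x)-C\epsilon(a^--x_2)\ge\max\{u_+,u_0\}(x),$$
where we used $e\le-\Phi_-$. On the displaced part we need only this weaker inequality, since for $y$ near $-\rho e_2$ the inequality (7.4) follows directly from that support property.

This proves (7.4) for $x$ near $0$, when $y$ is near $\pm\rho e_2$ or lies in $\mathcal Y$. If instead $y\in\Omega_0^*$ is near $0$, then $c(x,\cdot)-v_L$ is increasing in $y_1$. So it is bounded by its value on the base wall, and hence by $u_0(x)$.

Finally let $x$ be near $-\rho e_1$ and $y$ near $0$. Then $c(x,y)-u(x)\le v_L(y)$. Also $v_L\le v$ in $\mathcal Y$, since the two functions agree on $y_1=0$ and $\partial_1v_L\le-\rho/2<\partial_1v$.

Thus (7.4) holds throughout, with equality on the graph of $S$. So $S$ is the optimal mapping from $g$ to $f$.

**The dimension.** Let $\mathcal K$ be the intersection, over all generations, of the union of the bodies. It is a compact subset of $\Omega^*$. In every packet, the wall of index $-I$ separates two cells near $y'=0$, and $S$ jumps across it. The diameters of the bodies tend to zero and $\Sigma$ is relatively closed, so $\mathcal K\subset\Sigma$.

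Let $\nu$ be the probability measure on $\mathcal K$ which divides the mass of each packet equally among its children. By (3.11), a packet has at least $C^{-1}\tau^{1-n}\delta/\tilde\delta$ children. So a body of generation $j$ has mass at most
$$C_0C^j\,\delta_j\,r_j^{\,n-1}, \tag{7.7}$$
where $C_0$ depends on $r_0$.

Two children of a packet of size $r$ are at distance greater than $r^3$. Indeed, either they are separated in $y''$ by at least $r\tau$, or they are separated in $y_1$ by at least $\frac12w\theta r^{5/2}$.

Given a small ball of radius $\varrho$, choose $j$ with $r_j^3\le2\varrho<r_{j-1}^3$. The ball meets at most one body of generation $j$.

Let $\pi_i$ be the largest fraction of the mass of a body of generation $i$ which such a ball can contain. By (3.11),
$$\pi_i\le C(\varrho/r_i)^{n-1}\quad\text{if }\varrho\ge r_{i+1},\qquad \pi_i\le C(r_{i+1}/r_i)^{n-1}\pi_{i+1}\quad\text{if }\varrho<r_{i+1}.$$
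The number of generations between the sizes $r_j$ and $\frac12r_j^3$ is bounded. Hence $\pi_j\le C(\varrho/r_j)^{n-1}$.

Since $\delta_j=r_j^{10^{-5}}$ decreases doubly exponentially, (7.7) now gives, for small $\varrho$,
$$\nu(B_\varrho)\le\delta_j^{1/2}\varrho^{\,n-1}\le\varrho^{\,n-1+10^{-6}}.$$
By the mass distribution principle, $\dim_{\mathcal H}\mathcal K\ge n-1+10^{-6}$. Interchanging $x$ and $y$ again completes the proof of Theorem 1.1. $\square$

## 8. Examples

The first two examples prove Theorem 1.2. Our costs are the negatives of those in the minimization problem.

**Example 1. Power costs.** Let $c=-|x-y|^p/p$ with $p>1$, $p\ne2$. This cost is smooth and satisfies A2 for $x\ne y$. With $\gamma=(p-2)/(p-1)<1$ we have
$$A_{11}(e_1+te_2)=-(1+t^2)^{\gamma/2}-(p-2)(1+t^2)^{\gamma/2-1}.$$
This function of $t$ is not constant and grows sublinearly, so it is not convex. Hence A3w fails at some point, and Theorem 1.1 applies.

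**Example 2. Negative curvature.** Let $c=-\frac12\operatorname{dist}^2$ on a Riemannian manifold. Near the diagonal $c$ is smooth and satisfies A2. Loeper [L] showed that on the diagonal, for orthonormal $\xi,\eta$, the expression in A3w is a positive multiple of the sectional curvature of their plane. So Theorem 1.1 applies in every neighbourhood of a point with a negative sectional curvature. In particular it applies in every ball of hyperbolic space.

**Example 3. Positive curvature.** Figalli, Rifford and Villani [FRV] showed that A3w fails on sufficiently flat ellipsoids of revolution. Singular sets of dimension greater than one therefore also occur on real analytic surfaces of positive curvature.

## References

[C] Caffarelli, L.: The regularity of mappings with a convex potential, J. Amer. Math. Soc. 5 (1992), 99–104.

[CLLLW] Chen, S., Li, Q.-R., Li, Y., Liu, J., Wu, X.: Hausdorff dimension of the singular set in optimal transport, arXiv:2610.28228.

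[DF1] De Philippis, G., Figalli, A.: The Monge–Ampère equation and its link to optimal transportation, Bull. Amer. Math. Soc. 51 (2014), 527–580.

[DF2] De Philippis, G., Figalli, A.: Partial regularity for optimal transport maps, Publ. Math. IHÉS 121 (2015), 81–112.

[F] Figalli, A.: Regularity properties of optimal maps between nonconvex domains in the plane, Comm. Partial Differential Equations 35 (2010), 465–479.

[FK] Figalli, A., Kim, Y.-H.: Partial regularity of Brenier solutions of the Monge–Ampère equation, Discrete Contin. Dyn. Syst. 28 (2010), 559–565.

[FKM] Figalli, A., Kim, Y.-H., McCann, R.J.: Hölder continuity and injectivity of optimal maps, Arch. Ration. Mech. Anal. 209 (2013), 747–795.

[FRV] Figalli, A., Rifford, L., Villani, C.: On the Ma–Trudinger–Wang curvature on surfaces, Calc. Var. PDE 39 (2010), 307–332.

[KM] Kim, Y.-H., McCann, R.J.: Continuity, curvature, and the general covariance of optimal transportation, J. Eur. Math. Soc. 12 (2010), 1009–1040.

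[L] Loeper, G.: On the regularity of solutions of optimal transportation problems, Acta Math. 202 (2009), 241–283.

[M] Mooney, C.: Partial regularity for singular solutions to the Monge–Ampère equation, Comm. Pure Appl. Math. 68 (2015), 1066–1084.

[MR] McCann, R.J., Rakshit, A.: Discontinuities in optimal transport between nonconvex domains, arXiv:2611.03950.

[MTW] Ma, X.-N., Trudinger, N.S., Wang, X.-J.: Regularity of potential functions of the optimal transportation problem, Arch. Ration. Mech. Anal. 177 (2005), 151–183.

[TW] Trudinger, N.S., Wang, X.-J.: On the second boundary value problem for Monge–Ampère type equations and optimal transportation, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 8 (2009), 143–174.

[V] Villani, C.: Optimal transport, old and new, Springer, Berlin, 2009.

[Z] Zajíček, L.: On the differentiation of convex functions in finite and infinite dimensional spaces, Czechoslovak Math. J. 29 (1979), 340–348.
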